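\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Essential self-adjointness with trapping]{Essential self-adjointness of real principal type operators with trapped null trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the essential self-adjointness of real principal type operators on $\R^n$ in the presence of trapped null trajectories, and without convergence of the coefficients at infinity. For second order operators with Morse--Smale trapping, essential self-adjointness holds if and only if almost every null trajectory is non-trapping. The Morse--Smale condition cannot be removed. We also disprove, in both directions, the conjecture of Colin de Verdi\`ere and Le Bihan that classical and quantum completeness are equivalent on closed manifolds.
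\end{abstract}

\maketitle

\section{Introduction}

Let $P=\Op(p)$ be the Weyl quantization of a real symbol which is a polynomial of degree $m\ge2$ in $\xi$. Nakamura and Taira \cite{NT} proved that $P$ is essentially self-adjoint on $C_c^\infty(\R^n)$ if it is of real principal type, its coefficients converge at a polynomial rate at infinity, and no null trajectory is trapped. Here we allow trapping, and we ask which trapped trajectories are obstructions. Our condition on the coefficients is also weaker.

\begin{ass}\label{A}
Let $p=\sum_{|\alpha|\le m}a_\alpha(x)\xi^\alpha$ and $p_m=\sum_{|\alpha|=m}a_\alpha(x)\xi^\alpha$, with $a_\alpha\in C^\infty(\R^n;\R)$. There are $0\le\theta<1/(m-1)$ and $c>0$ such that
\[
|\pa_x^\beta a_\alpha(x)|\le C_\beta\jap{x}^{\theta(m-|\alpha|)-|\beta|},\qquad |\pa_\xi p_m(x,\xi)|\ge c|\xi|^{m-1}.
\]
For $|\alpha|=m$, we have $|x|\,|\pa_xa_\alpha(x)|\to0$ as $|x|\to\infty$.
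\end{ass}

We write $H_a=\pa_\xi a\cdot\pa_x-\pa_xa\cdot\pa_\xi$ and $H=|\xi|^{1-m}H_{p_m}$. The flow $\Phi_t$ of $H$ commutes with dilations in $\xi$, so it acts on the cosphere bundle $S^*\R^n$. It preserves $\Sigma=\{p_m=0\}\subset S^*\R^n$. A trajectory in $\Sigma$ is \emph{forward} (\emph{backward}) \emph{trapped} if it is bounded for $t\ge0$ ($t\le0$), and \emph{non-trapping} if it is neither.

For a closed trajectory $\gamma\subset\Sigma$ of period $T$, define $\lambda_\gamma>0$ by
\[
\Phi_T(x,\xi)=(x,\lambda_\gamma^{-1}\xi)\quad\text{over }\gamma .
\]
The \emph{multipliers} of $\gamma$ are the eigenvalues of its linearized Poincar\'e map in $\Sigma$. Let $\kappa_\gamma^-$ and $\kappa_\gamma^+$ be their smallest and largest moduli. We call $\gamma$ \emph{hyperbolic} if no multiplier has modulus $1$. It is then \emph{attracting} if $\kappa^+_\gamma<1$, \emph{repelling} if $\kappa^-_\gamma>1$, and a \emph{saddle} otherwise. Its stable and unstable manifolds in $\Sigma$ are denoted by $W^s(\gamma)$ and $W^u(\gamma)$. We replace the null non-trapping condition by the following Morse--Smale condition.

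\begin{ass}\label{B}
There are hyperbolic closed trajectories $\gamma_1,\dots,\gamma_J$ in $\Sigma$, $J\ge0$, such that:
\begin{enumerate}
\item Each forward (backward) trapped trajectory in $\Sigma$ converges to some $\gamma_j$ as $t\to\infty$ ($t\to-\infty$).
\item If a non-closed trajectory lies in $W^u(\gamma_j)\cap W^s(\gamma_k)$, then $j<k$ and the two manifolds are transversal in $\Sigma$ along it.
\end{enumerate}
\end{ass}

\begin{thm}\label{main}
Let $P$ satisfy Assumption~\ref{A}.
\begin{enumerate}
\item If Assumption~\ref{B} holds and
\begin{equation}\label{cond}
\kappa^-_\gamma<\lambda_\gamma^{2-m}<\kappa^+_\gamma\quad\text{for }\gamma=\gamma_1,\dots,\gamma_J,
\end{equation}
then $P$ is essentially self-adjoint on $C_c^\infty(\R^n)$.
\item If $\Sigma$ contains an attracting or repelling hyperbolic closed trajectory, then $P$ is not essentially self-adjoint on $C_c^\infty(\R^n)$.
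\end{enumerate}
\end{thm}

For $m=2$, condition \eqref{cond} says that every $\gamma_j$ is a saddle, so the criterion is exact.

\begin{cor}\label{cor}
Let $m=2$. Under Assumptions~\ref{A} and \ref{B}, the following are equivalent:
\begin{enumerate}
\item[(a)] $P$ is essentially self-adjoint on $C_c^\infty(\R^n)$.
\item[(b)] No $\gamma_j$ is attracting or repelling.
\item[(c)] Almost every point of $\Sigma$ is non-trapping.
\item[(d)] Almost every integral curve of $H_{p_2}$ in $p_2^{-1}(0)$ is complete.
\end{enumerate}
\end{cor}

\begin{rem}
The theorem of \cite{NT} is contained in the case $J=0$. Even there we allow top order coefficients with no limit, such as $b_\alpha+\e\sin\log\log(3+|x|^2)$, and growing lower order terms. The range of $\theta$ is optimal for $m=2$ up to its endpoint, since $D_x^2-\jap{x}^{2\theta}$ on $\R$ is not essentially self-adjoint for $\theta>1$ (\cite[\S X.1]{RS}).
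\end{rem}

One would like Corollary~\ref{cor} to hold without Assumption~\ref{B}. The next theorem shows that it does not, and that both parts of Theorem~\ref{main} apply to wave operators. We normalize $\Box_g$ to have principal symbol $\sum g^{jk}\xi_j\xi_k$. The letter $V$ stands for a symmetric first order operator with $C_c^\infty$ coefficients.

\begin{thm}\label{examples}
For each of the following properties there is a metric $g$ on $\R^n$, constant outside a compact set, which has it.
\begin{enumerate}
\item $g$ is Lorentzian and null incomplete, Assumption~\ref{B} holds with $J=4$, and $\Box_g$ is essentially self-adjoint (any $n\ge3$).
\item $g$ is Lorentzian and $\Sigma$ contains an attracting hyperbolic closed trajectory (any $n\ge3$).
\item $g$ is Lorentzian, almost every point of $\Sigma$ is non-trapping, and some $\Box_g+V$ is not essentially self-adjoint ($n=3$).
\item $g$ has signature $(2,2)$ and is geodesically complete, and some $\Box_g+V$ is not essentially self-adjoint ($n=4$).
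\end{enumerate}
\end{thm}

Colin de Verdi\`ere and Le Bihan \cite{CL} conjectured that a symmetric second order operator on a closed manifold is essentially self-adjoint if and only if the Hamilton flow of its symbol is complete. Both implications fail for wave operators, even if null sets of geodesics are ignored.

\begin{thm}\label{closed}
\begin{enumerate}
\item There is a closed real analytic Lorentzian $3$-manifold on which a non-empty open set of null geodesics is incomplete and $\Box_g$ is essentially self-adjoint on $C^\infty$.
\item There is a closed real analytic Lorentzian $4$-manifold which is geodesically complete and on which $\Box_g$ is not essentially self-adjoint on $C^\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
Three questions are not settled here: saddles violating \eqref{cond} when $m\ge3$; the endpoint $\theta=1/(m-1)$; and whether completeness suffices for Lorentzian metrics on $\R^n$ satisfying Assumption~\ref{A}.
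\end{rem}

Essential self-adjointness of wave operators was proved by Vasy \cite{Va} on Lorentzian scattering spaces, and by Jia, Molodyk and Sussman \cite{JMS} on radiative spacetimes. Nakamura and Taira simplified their proof in \cite{NT2} and treated asymptotically static spacetimes in \cite{NT3}; see also \cite{WZ}. These works cover geometries at infinity which we do not consider, but in all of them null geodesics escape. On asymptotically Minkowski spaces, non-trapping implies completeness \cite{T2}. A Fredholm theory with normally hyperbolic trapping is developed by Amar \cite{Am}.

The conjecture of \cite{CL} is proved there for generic Lorentzian tori and for operators on the circle with zeros of finite order. Taira \cite{T1} proved it for real principal type operators on the circle, and Mehdi and Olbrich \cite{MO} confirmed it on certain locally symmetric spaces. Theorem~\ref{main}~(2) extends the non-self-adjointness mechanism of \cite{CL,T1} to all dimensions and orders. Kami\'nski \cite{K} found a complete non-compact spacetime on which $\Box_g$ is not essentially self-adjoint. His example, like Theorem~\ref{closed}, is in the tradition of the one-dimensional examples of Rauch and Reed \cite{RR}.

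Our estimates at infinity are radial estimates in the sense of \cite{M,NT,NT2}, with weights of variable order as in \cite{FS}. At a saddle we combine module regularity \cite{HMV} with an idea of Dyatlov \cite{Dy}: a function defining the unstable manifold yields a Lipschitz bound for a defect measure. The new difficulty is that the frequency changes exponentially along $\gamma$, and an $L^2$ solution lies below the threshold $H^{(m-1)/2}$ of the radial estimates.

Section~\ref{pre} fixes the calculus. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{proof}, and Theorems~\ref{examples} and \ref{closed} in Sections~\ref{secex} and \ref{secclosed}. Appendix~\ref{appa} contains the facts on classical trajectories, and Appendix~\ref{appb} a lemma on ordinary differential equations.

\section{Preliminary}\label{pre}

We may assume $\theta>0$. We set $v=\pa_\xi p_m$ and
\[
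\Lambda=\bigl(|\xi|^2+4\jap{x}^{2\theta}\bigr)^{1/2},\qquad
w=\frac{(|v|^2+\jap{x}^{2\theta(m-1)})^{1/2}}{\jap{x}},\qquad
\omega=\frac{x\cdot v}{\jap{x}^2w}.
\]
Thus $\Lambda\ge2$, $w\asymp\Lambda^{m-1}/\jap{x}$ and $|\omega|\le1$. Let $S(\mu)$ be the class of symbols with
\[
|\pa_x^\alpha\pa_\xi^\beta a|\le C_{\alpha\beta}\,\mu\jap{x}^{-|\alpha|}\Lambda^{-|\beta|},
\]
and let $S_+(\mu)=\bigcap_{\delta>0}S(\mu\Lambda^\delta)$. Then $p\in S(\Lambda^m)$ and $\omega\in S(1)$.

A \emph{weight} is a function $\mu=ce^G$, where $c>0$ and $G\in S_+(1)$ is real with $|G|\le C\log\Lambda$. In a family of weights, the bounds on $G$ are required to be uniform. Weights are admissible for the H\"ormander metrics $\Lambda^{2\delta}(dx^2/\jap{x}^2+d\xi^2/\Lambda^2)$ with small $\delta>0$, so the calculus of \cite[\S\S18.4--18.6]{Ho} applies. In particular, symbols in $S_+(\Lambda^{-\delta})$ give compact operators. For $b\in S_+(\mu)$, the symbol of $i[P,\Op(b)]$ is $H_pb$ modulo $S_+(\mu w\Lambda^{-1})$.

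If $b=(1+\mu)^{-1}$, we may apply the last statement to both $b$ and $1-b$. With $d=b(1-b)$ this gives
\begin{equation}\label{comm}
i[P,\Op(b)]=\Op(-d\,H_p\log\mu+r),\qquad r\in S_+(dw\Lambda^{-1}).
\end{equation}

\begin{lem}\label{pos}
Let $\mu$ be a weight, and let $a\in S_+(\mu)$ be real with $a\ge c\mu$ outside a compact set, $c>0$. For every $N$ there is $r\in S_+(\mu\Lambda^{-N})$ with $\Op(a)\ge\Op(r)$ on $\mathcal S(\R^n)$. This holds uniformly for families.
\end{lem}

\begin{proof}
After changing $a$ on the compact set, we have $a^{\pm1/2}\in S_+(\mu^{\pm1/2})$. The usual iteration starting from $a^{1/2}$ gives a real symbol $q$ with $a-q\#q\in S_+(\mu\Lambda^{-N})$.
\end{proof}

\begin{lem}\label{ident}
Let $u\in L^2$, $Pu=iu$, and $B=\Op(b)$ with $b\in S_+(\Lambda^{-m-1})$ or $b\in S(\Lambda^{1-m})$. Then $(i[P,B]u,u)=2(Bu,u)$.
\end{lem}

\begin{proof}
In the first case $PB$ and $BP$ are bounded, and we approximate $u$ by Schwartz functions. In the second we use $b(1+\e\Lambda)^{-2}$. The commutators then have symbols bounded in $S(1)$ and converge weakly.
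\end{proof}

We fix $0<\sigma<1/\theta-(m-1)$ and set $\Omega=\{w\ge\Lambda^{-\sigma}\}$.

\begin{lem}\label{far}
As $|x|\to\infty$ in $\Omega$,
\[
H_p\log\jap{x}=w(\omega+o(1)),\quad H_p\omega=w(1-\omega^2+o(1)),\quad H_p\log\Lambda=o(w).
\]
\end{lem}

\begin{proof}
In $\Omega$ we have $\jap{x}^\theta\le C\Lambda^{\theta(m-1+\sigma)}=o(\Lambda)$. Hence $|v|/(\jap{x}w)\to1$, and Assumption~\ref{A} gives
\[
\pa_\xi p=v+o(|v|),\qquad \pa_xp=o(w\Lambda),\qquad \pa_xv=o(w),\qquad \pa_x\Lambda=o(\Lambda/\jap{x}).
\]
It follows that $H_px=v+o(|v|)$, $H_p(v/(\jap{x}w))=o(w)$ and $H_p\Lambda=o(w\Lambda)$. The formulas follow from these.
\end{proof}

We use three more standard facts.

First, if $Pu=iu$, then $\WF(u)$ is a closed invariant subset of $\Sigma$, and microlocal $H^s$-regularity propagates along trajectories (\cite[\S26.1]{Ho}).

Second, let $L$ be a first order system with real scalar principal symbol $q$, and let $A_1,A_2,A_3$ have order $0$ and compactly supported kernels. Suppose each point of $\WF'(A_1)$ flows under $-H_q$ into the elliptic set of $A_2$, staying in that of $A_3$. Then
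\begin{equation}\label{pos-est}
\norm{A_1f}\le C\bigl(\norm{A_2f}+\norm{A_3Lf}+\norm{f}_{H^{-N}}\bigr),
\end{equation}
uniformly when the zeroth order part of $L$ stays in a bounded set. This is \cite[Theorem~E.47]{DZ}, whose proof applies to such systems.

Third, if $f_j\to0$ weakly in $L^2$ with supports in a fixed compact set, then a subsequence has a \emph{defect measure} \cite{Ge}. This is a finite measure $\nu\ge0$ on $S^*\R^n$ such that $(\Op(a)f_j,f_j)\to\int a\,d\nu$ for all $a$ homogeneous of degree $0$.

Homogeneous symbols are always cut off near $\xi=0$.

\section{Proof of Theorem~\ref{main}}\label{proof}

The hypotheses of (1) are invariant under $P\mapsto-P$, which reverses the flow and inverts $\lambda_\gamma$ and the multipliers. So it is enough to show that
\[
u\in L^2(\R^n),\quad Pu=iu
\]
implies $u=0$. We fix such a $u$. By Lemma~\ref{linear}, $\lambda_{\gamma_j}\ne1$ for all $j$. The main step is the following.

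\begin{prop}\label{wf}
Under the hypotheses of Theorem~\ref{main}~(1), $\WF(u)$ is contained in the union of the $W^u(\gamma_j)$ with $\lambda_{\gamma_j}<1$.
\end{prop}

We prove it in Subsections~\ref{incoming} and \ref{saddle}, and deduce $u=0$ in Subsection~\ref{vanish}. Part (2) is proved in Subsection~\ref{sink}.

\subsection{Regularity in the incoming region}\label{incoming}

\begin{prop}\label{in}
For each $N\ge0$ there is $R$ such that $\Op(a)u$ is bounded in $L^2$ when $a$ ranges over a bounded subset of $S(\Lambda^N)$ and is supported in $\{\jap{x}\ge2R,\ \omega\le-1/3\}$. Consequently, every point of $\WF(u)$ is backward trapped.
\end{prop}

\begin{proof}
Let $\chi=\chi_1(\jap{x}/R)\chi_2(\omega)$. Here $\chi_1$ increases from $0$ to $1$ on $[1,2]$, $\chi_2$ decreases from $1$ to $0$ on $[-1/3,-1/4]$, and both are constant on either side of these intervals. Put $M=m+1+1/\theta$, $s=M+2N+2$, and
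\[
b_\e=\jap{x}\Lambda^{-M}\Lambda_\e^{s\chi},\qquad \Lambda_\e=\frac{\Lambda}{1+\e\Lambda}\ge1,\qquad 0\le\e\le\tfrac12 .
\]
This is a family of weights, and $b_\e\in S_+(\Lambda^{-m-1})$ for each $\e>0$. We consider three regions.

For large $R$, Lemma~\ref{far} gives $H_p\chi\le0$ on $\Omega\cap\operatorname{supp}\chi$, and hence $H_p\log b_\e\le-w/8$ there. Outside $\Omega$ we have $|H_p\log b_\e|\le C\Lambda^{-\sigma}\log\Lambda$, which is at most $1/2$ outside a compact set. Outside $\operatorname{supp}\chi$, the functions $b_\e(1+w)$ and $H_pb_\e$ are bounded. Therefore
\[
b_\e-H_pb_\e+C\ge c\mu_\e,\qquad \mu_\e=1+b_\e(1+w),
\]
uniformly in $\e$. The left hand side is the symbol of
\[
2\Op(b_\e)-i[P,\Op(b_\e)]-\Op(b_\e^{1/2})^2+C
\]
modulo $S_+(\mu_\e\Lambda^{-1})$. By Lemmas~\ref{pos} and \ref{ident}, $\norm{\Op(b_\e^{1/2})u}\le C\norm{u}$. Letting $\e\to0$, we get $\Op(b_0^{1/2})u\in L^2$. The symbols $a$ are bounded in $S_+(b_0^{1/2}\Lambda^{-1})$, so a parametrix of $\Op(b_0^{1/2})$ gives the first claim.

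By Lemma~\ref{escape}, a trajectory which is not backward trapped enters the above region for every $R$. Hence $u$ is in $H^N$ along it, for every $N$.
\end{proof}

\subsection{Regularity at a closed trajectory}\label{saddle}

\begin{prop}\label{red}
Let $\gamma\subset\Sigma$ be a hyperbolic closed trajectory with $\lambda=\lambda_\gamma>1$ and $\kappa=\kappa_\gamma^-<\lambda^{2-m}$. If $\WF(u)\cap W^s(\gamma)\subset\gamma$, then $\WF(u)\cap\gamma=\emptyset$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{wf}]
We show by induction on $k$ that $\gamma_k$ misses $\WF(u)$ whenever $\lambda_{\gamma_k}>1$. Suppose $\rho\in\WF(u)\cap W^s(\gamma_k)\setminus\gamma_k$. By Proposition~\ref{in} and Assumption~\ref{B}, $\rho\in W^u(\gamma_j)$ for some $j<k$. Since $\WF(u)$ is closed and invariant, $\gamma_j\subset\WF(u)$. But $\lambda_{\gamma_j}>1$ by Lemma~\ref{linear}~(2), contrary to the induction hypothesis. So there is no such $\rho$, and Proposition~\ref{red} applies to $\gamma_k$. Finally, each point of $\WF(u)$ lies in some $W^u(\gamma_j)$ with $\gamma_j\subset\WF(u)$, and then $\lambda_{\gamma_j}<1$.
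\end{proof}

It remains to prove Proposition~\ref{red}. By Lemma~\ref{average} applied to $-H$, there is $\tau(x,\xi)>0$, homogeneous of degree $1$, with $H\tau<0$ on $\gamma$. We set
\[
q=\tau^{1-m}p_m,\qquad \beta=-H_q\log\tau .
\]
On $\Sigma$, $H_q$ is a positive multiple of $H$. In this subsection $\Phi_t$ denotes the flow of $H_q$, and $T$ is the corresponding period. By Lemma~\ref{linear}, $\gamma$ is hyperbolic in $S^*\R^n$, with the same stable manifold as in $\Sigma$. Let $W$ be its local unstable manifold in $S^*\R^n$. It is smooth, and its codimension $d$ is positive because $\kappa<1$.

Near $\gamma$ we have $\WF(u)\subset W$. Otherwise there are points of $\WF(u)\setminus W$ tending to $\gamma$. Their backward trajectories leave a fixed small neighborhood of $\gamma$ after longer and longer times. The exit points accumulate at a point of $\WF(u)\cap W^s(\gamma)\setminus\gamma$, which is excluded.

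The complexified conormal bundle of $W$ is trivial near the circle $\gamma$. So the ideal of functions vanishing on $W$ has complex generators $\phi^0=(\phi^0_1,\dots,\phi^0_d)$, and $H_q\phi^0=-C^0\phi^0$ for a smooth matrix $C^0$. Along $\gamma$ this is the linearized flow on the normal bundle of $W$, which is contracting. By Floquet's theorem we can choose $\phi^0$ so that $\Re C^0=(C^0+C^{0*})/2$ is positive definite on $\gamma$. We put $\phi=\tau\phi^0$.

We now fix a neighborhood $U$ of $\gamma$ in which
\[
\WF(u)\subset W,\qquad \beta>0,\qquad H_q\phi=-(\beta+C^0)\phi,\qquad \Re C^0\ge c_0>0 .
\]
We take $W\cap U$ to be a sublevel set of a Lyapunov function $\varrho$ on $W$, with $\varrho=0$ on $\gamma$ and $\varrho,H_q\varrho>0$ on $W\setminus\gamma$. Choose $0\le\chi\in C_c^\infty(U)$ with $\chi=1$ near $\gamma$ and $H_q\chi\le0$ near $W$. Operators are taken with compactly supported kernels, and equations hold microlocally in $U$.

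Let $L=\Op(\tau^{1-m})(P-i)$ and $Z_a=\Op(\phi_a)$. Let $u_j$ be the vector with components $Z_{a_1}\cdots Z_{a_j}u$, where $1\le a_1,\dots,a_j\le d$. We have $Lu=0$, and the commutator of $Z_a$ with an operator of order $0$ has order $0$. Hence
\begin{equation}\label{system}
iLu_j+\Op(C_j)u_j=\sum_{l<j}R_{jl}u_l,\qquad \Re C_j\ge j(\beta+c_0).
\end{equation}
Here $R_{jl}$ has order $0$, and $C_j$ is the sum of $\beta+C^0$ acting on each of the $j$ indices.

Fix $s>0$, and set $\tau_\e=\tau/(1+\e\tau)$ and $M_\e=1+\norm{\Op(\chi\tau_\e^s)u}$.

\begin{lem}\label{module}
Let $a$ range over symbols supported in a fixed compact subset of $U$ and bounded in $S(\tau_\e^s)$. Then, uniformly in $0<\e\le1$,
\[
\norm{\Op(a)u}+\norm{\Op(a)u_1}\le CM_\e .
\]
\end{lem}

\begin{proof}
Let $k$ be a large integer, chosen below. For $0<\delta\le1$ we set
\[
\mu=\tau_\e^s(1+\delta\tau)^{-k-1},\qquad N_j=1+\sum_{l\le j}\norm{\Op(\chi\mu)u_l}\quad(0\le j\le k).
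\]
Each $\Op(\chi\mu)u_l$ is in $H^1$, which justifies the pairings below. All constants are independent of $\e$ and $\delta$.

For $a$ bounded in $S(\mu)$ and supported in a fixed compact subset of $U$, we have
\begin{equation}\label{spread}
\norm{\Op(a)u_j}\le CN_j .
\end{equation}
Indeed, $u$ is smooth in $U\setminus W$, and each point of $W\cap U$ flows backward within $U$ into $\{\chi=1\}$. By \eqref{system}, the vector $\Op(\mu)(u_0,\dots,u_j)$ solves a system with principal symbol $q$ and uniformly bounded zeroth order part. So \eqref{pos-est} applies.

Next we pair \eqref{system} for $j=k$ with $\Op(\chi^2\mu^2)u_k$ and take twice the real part. The right hand side is $O(N_kN_{k-1})$ by \eqref{spread}. The left hand side is the quadratic form, at $u_k$, of an operator with principal symbol
\[
e=-H_q(\chi^2\mu^2)+\chi^2\mu^2(2\Re C_k+l_0).
\]
Here $l_0$ is the principal symbol of the zeroth order operator $i(L-L^*)$, and does not depend on $k$. Since $H_q\log\mu\le(k+1)\beta$, we have near $W$
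\[
e\ge\chi^2\mu^2(2kc_0-2\beta+l_0)\ge\chi^2\mu^2,
\]
provided $k$ is large. The part away from $W$ contributes $O(1)$. The error in the sharp G\aa rding inequality for systems is the form of a symbol in $S(\mu^2\tau^{-1})$. It is $O(N_kN_{k-1})$ by \eqref{spread}, because $\Op(\tau^{-1})Z_a$ has order $0$. We conclude that
\begin{equation}\label{top}
N_k\le CN_{k-1}.
\end{equation}

Since $\bar\phi_a$ also vanishes on $W$, we can write
\[
Z_a^*\Op(\chi\mu)^*\Op(\chi\mu)=\sum_bA_bZ_b+A_0
\]
with symbols of $A_b,A_0$ in $S(\mu^2)$. Apply this to $Z_af$ and pair with $f$, where $f$ is a component of $u_{j-1}$. By \eqref{spread} we get $N_j^2\le CN_{j-1}N_{j+1}$ for $1\le j<k$. Together with \eqref{top}, this gives
\[
N_1/N_0\le CN_k/N_{k-1}\le C'.
\]
The lemma follows from \eqref{spread} on letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{red}]
It suffices to show that $M_\e$ is bounded for every $s>0$. Suppose $M_\e\to\infty$ along a sequence $\e\to0$. Choose $c$ so that the compact set $E=W\cap\{\varrho\le c\}\subset U$ contains $W\cap\operatorname{supp}\chi$. Choose $\tilde\chi\in C_c^\infty(U)$ equal to $1$ on an open set $U_1\supset E\cup\operatorname{supp}\chi$, and set
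\[
f_\e=M_\e^{-1}\Op(\tilde\chi\tau_\e^s)u .
\]
By Lemma~\ref{module}, $f_\e$ and $Z_af_\e$ are bounded in $L^2$. Also $f_\e\to0$ in $H^{-s}$. Let $\nu$ be a defect measure of $f_\e$. It is supported in $W\cap\Sigma$ and $\int\chi^2d\nu=1$, so $\nu(E)>0$. We derive incompatible bounds for $\nu(\Phi_{-t}E)$.

\emph{Lower bound.} Let $0\le a\in C_c^\infty(U_1)$ and $b=a\tau_\e^{2s}\tau^{1-m}$. Then
\[
H_{p_m}b=\tau_\e^{2s}\Bigl(\tau^{1-m}H_{p_m}a+(m-1)\beta a-\frac{2s\beta a}{1+\e\tau}\Bigr).
\]
We apply Lemma~\ref{ident} to $b$ and divide by $M_\e^2$. The last term above is non-positive, and terms of lower order tend to $0$. As $\tau^{1-m}H_{p_m}=H_q$ on $\Sigma$, the sharp G\aa rding inequality yields
\[
\int\bigl(H_qa+(m-1)\beta a\bigr)\,d\nu\ge0 .
\]
The function $a_t=(a\circ\Phi_t)(\tau/\tau\circ\Phi_t)^{m-1}$ solves $\pa_ta_t=H_qa_t+(m-1)\beta a_t$. If $a$ is supported close to $E$, then $W\cap\operatorname{supp}a_t$ stays in $U_1$ for $t\ge0$, so $\int a_t\,d\nu$ is non-decreasing. Let $a$ decrease to the indicator function of $E$. Since $\Phi_{-t}E$ shrinks to $\gamma$, we obtain
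\begin{equation}\label{lower}
\nu(E)\le\lambda^{(m-1+o(1))t/T}\,\nu(\Phi_{-t}E)\quad\text{as }t\to\infty .
\end{equation}

\emph{Upper bound.} Let $\psi$ be real, homogeneous of degree $1$ and zero on $W$. Let $Y$ be the vector field induced by $H_\psi$ on $S^*\R^n$. Since $\Op(\psi)f_\e$ is bounded in $L^2$, the limit of $(i[\Op(\psi),\Op(a)]f_\e,f_\e)$ satisfies
\[
\Bigl|\int Ya\,d\nu\Bigr|\le C\sup|a|,\qquad a\in C_c^\infty(U_1).
\]
Thus, in a flow box where $Y=\pa_{y_1}$, the derivative $\pa_{y_1}(\zeta\nu)$ is a finite measure for any cut-off $\zeta$. Integrating in $y_1$, we find for Borel subsets $X$ of a smaller box
\begin{equation}\label{lip}
\nu(X)\le C\sup\{\text{length of }X\cap\ell\ :\ \ell\text{ an integral curve of $Y$ in the box}\}.
\end{equation}

Fix $\rho\in\gamma$ and a section through $\rho$ in $S^*\R^n$. Let $F$ be the return map, and $\pi$ the local projection onto the section along the flow. Let $E_1$ be the sum of the generalized eigenspaces of $dF(\rho)$ for eigenvalues of modulus at least $\lambda/\kappa$, and $E_2$ the sum of the others. By Lemma~\ref{linear}~(3), we can choose $\psi$ so that $d\pi\,Y(\rho)\in E_1\setminus\{0\}$. By hypothesis we can choose $\lambda'$ with
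\[
\lambda^{m-1}<\lambda'<\lambda/\kappa,
\]
and larger than the moduli of the eigenvalues on $E_2$.

With suitable norms on $E_1$ and $E_2$, the following holds for $z,z'$ in the section close to $\rho$. If $|(z-z')_2|\le|(z-z')_1|$, then the same is true for $Fz,Fz'$, and $|(Fz-Fz')_1|\ge\lambda'|(z-z')_1|$. In a small flow box of $Y$, two points $y,y'$ on one integral curve project to such a pair, and $|y-y'|\le C|(\pi y-\pi y')_1|$. If $y,y'\in\Phi_{-t}E$, the first $(1+o(1))t/T$ iterates of $\pi y$ and $\pi y'$ stay close to $\rho$. Hence $|y-y'|\le(\lambda')^{-(1+o(1))t/T}$.

We cover $\gamma$ by finitely many such boxes. Then \eqref{lip} gives
\[
\nu(\Phi_{-t}E)\le(\lambda')^{-(1+o(1))t/T}.
\]
With \eqref{lower} this implies $\nu(E)=0$, a contradiction.
\end{proof}

\subsection{Vanishing of the solution}\label{vanish}

We construct a function which tends to infinity in phase space and increases along the flow wherever $u$ is not known to be regular. Let
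\[
G_0=\log\Lambda+\log\jap{x}+\omega .
\]
We have $\omega+1-\omega^2\ge1/4$ for $-1/2\le\omega\le1$. By Lemma~\ref{far}, for large $R_1$,
\begin{equation}\label{G0}
H_pG_0\ge w/5\quad\text{on }\Omega\cap\{|x|\ge R_1,\ \omega\ge-1/2\}.
\end{equation}
We also take $R_1>R_0$ and $R_1>3R$, with $R_0$ from Lemma~\ref{escape} and $R$ from Proposition~\ref{in} for $N=m-1$.

For bounded $x$, $G_0$ differs by a symbol of order $-1$ from
\[
G_1=\log|\xi|+\log\jap{x}+\omega_0,\qquad \omega_0=\frac{x\cdot v}{\jap{x}|v|}.
\]
By Proposition~\ref{in} and Lemma~\ref{escape}, $\omega_0>0$ on $\WF(u)\cap\{|x|\ge R_0\}$, so $|x|$ increases along the flow there. Hence $\WF(u)\cap\{|x|\le R_1\}$ is compact and backward invariant. By Proposition~\ref{wf} and Lemma~\ref{average}, there is $\ell$, homogeneous of degree $0$, with $H(G_1+\ell)>0$ on this set. We may assume $\ell=0$ for $|x|\ge R_1+1$.

Let $\psi(|x|)$ be smooth and non-decreasing, constant outside $[R_0,R_1+2]$, with $\psi'>0$ on $[R_1,R_1+1]$. For large $K$, we have $H(G_1+\ell+K\psi)>0$ on all of $\WF(u)$. We set
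\[
G=(m+1)(G_0+\ell+K\psi).
\]
Then $H_pG\in S(w)$, and $w\le1$ outside $\Omega$. Combining these facts with \eqref{G0}, we get
\begin{equation}\label{G}
H_pG+C(1+\vartheta w)\ge c(1+w)\quad\text{on }\R^{2n},
\end{equation}
where $\vartheta=\vartheta_1+\vartheta_2$ and $0\le\vartheta_j\in S(1)$. Here $\vartheta_1$ is supported as in Proposition~\ref{in} and equals $1$ on $\{|x|\ge R_1,\ \omega\le-1/2\}$. The symbol $\vartheta_2$ is compactly supported in $x$ and vanishes in a conic neighborhood of $\WF(u)$.

Let $b_\e=(1+\e e^G)^{-1}\in S(\Lambda^{-m-1})$ and $d_\e=b_\e(1-b_\e)$, for $0<\e\le1$. Both are bounded in $S(1)$, and $b_\e\to1$, $d_\e\to0$ pointwise. By \eqref{comm}, \eqref{G} and Lemma~\ref{pos} with the weight $d_\e(1+w)$,
\[
i[P,\Op(b_\e)]\le C\Op(d_\e)+C\Op(d_\e\vartheta w)+\Op(r_\e),
\]
with $r_\e$ bounded in $S(d_\e)$. The operators $\Op(d_\e)$ and $\Op(r_\e)$ tend weakly to $0$. The functions $\Op(d_\e\vartheta w)u$ are bounded in $L^2$ by the choice of $\vartheta$, and they tend to $0$ in $\mathcal S'$. Now Lemma~\ref{ident} gives
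\[
2\norm{u}^2=\lim_{\e\to0}(i[P,\Op(b_\e)]u,u)\le0 .
\]
This proves Theorem~\ref{main}~(1). \qed

\subsection{Attracting trajectories}\label{sink}

We prove (2). Replacing $P$ by $-P$ if necessary, we assume $\gamma$ is attracting. Then $\lambda_\gamma<1$ by Lemma~\ref{linear}. The multiplier of the flow of $H$ transversal to $\Sigma$ is $\lambda_\gamma^m$, so $\gamma$ is attracting in $S^*\R^n$. Near $\gamma$ there are thus $\varrho\asymp\operatorname{dist}(\cdot,\gamma)^2$ with $H\varrho\le-c\varrho$ and, by Lemma~\ref{average}, a compactly supported $\ell$ with $H(\log|\xi|+\ell)>0$.

Let $k\in S(1)$ be equal to $m+1$ outside a small conic neighborhood of $\gamma$. Inside it and for large $\xi$, let $k=F(\varrho)$, where $F$ is non-decreasing, $F(0)=-1/2$, and $F'>0$ where $F\le m$. We set
\[
G=k(\log\Lambda+\ell),\qquad b=(1+e^G)^{-1},\qquad d=b(1-b).
\]
The operator $B=\Op(b)$ is bounded.

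On $\{k\le m\}$ we have $H_pG\le-cw$ for large $\xi$. Where $k\le-1/4$ this comes from $kH(\log|\xi|+\ell)$, and elsewhere from $(Hk)\log|\xi|$. On this set we also have $b\le Cd\Lambda^{1/2}=o(dw)$. On $\{k\ge m\}$ we have $b+dw+|H_pb|=O(\Lambda^{-3/4})$. By \eqref{comm}, Lemma~\ref{pos} applies to $i[P,B]-B+\Op(\Lambda^{-1/2})$ with the weight $dw+\Lambda^{-1/2}$. Hence
\[
i[P,B]\ge B-K\quad\text{on }C_c^\infty(\R^n),\qquad K\text{ compact}.
\]

Suppose the closure $\bar P$ is self-adjoint. The inequality extends, as a form, to $D(\bar P)$. Let $f_j\in C_c^\infty$ be normalized wave packets at a point of $\gamma$ with frequencies tending to infinity. Then $f_j\to0$ weakly and $(Bf_j,f_j)\to1$. With $f_j(t)=e^{-it\bar P}f_j$,
\[
\frac{d}{dt}(Bf_j(t),f_j(t))\ge(Bf_j(t),f_j(t))-(Kf_j(t),f_j(t)).
\]
The last term is bounded and tends to $0$ for each $t$. So $\liminf_j(Bf_j(t),f_j(t))\ge e^t$ for all $t>0$, which is impossible since $B$ is bounded. \qed

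\begin{proof}[Proof of Corollary~\ref{cor}]
Theorem~\ref{main} gives (a)$\Leftrightarrow$(b). The stable and unstable manifolds of a saddle have measure zero, so (b) implies (c). By Lemma~\ref{escape}, (c) implies (d). If $\gamma_j$ is attracting, then $\lambda_{\gamma_j}<1$, so $|\xi|$ grows exponentially under $\Phi_t$ on the open set $W^s(\gamma_j)$. There $\int_0^\infty|\xi|^{-1}dt<\infty$, which means that $H_{p_2}$ is incomplete. The repelling case is symmetric, so (d) implies (b).
\end{proof}

\section{Proof of Theorem~\ref{examples}}\label{secex}

Let $p_2$ be the dual metric. Acting on half-densities, $\Box_g$, $\Op(p_2)$ and the expression $\sum D_jg^{jk}D_k$ in any coordinates differ by smooth potentials. These potentials are bounded where we use them, so we ignore them.

\subsection{Lorentzian metrics}

On $\R_t\times\R^2\times\R^{n-3}_z$, let $(r,\varphi)$ be polar coordinates in $\R^2$, and let $y=(r-4,z)$. Let $(\tau,\ell,\eta)$ be dual to $(t,\varphi,y)$. Take $0\le\chi(t,y)\le1$, equal to $1$ on $\mathcal U=\{t^2+|y|^2\le4\}$ and supported in $\{t^2+|y|^2<9\}$. For $h(t,y)$ negative outside $\mathcal U$, we set
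\[
p_2=|\eta|^2+\chi\,(h\tau^2+2\ell\tau)+(1-\chi)(r^{-2}\ell^2-\tau^2).
\]
The $(\tau,\ell)$ block has negative determinant, so $g$ is Lorentzian. The covector $dt$ is timelike outside $\mathcal U\cap\{h\ge0\}$, and there $Ht\ne0$ on $\Sigma$.

In $\mathcal U$, a null trajectory with $\tau=0$ has $\eta=0$ and leaves $\mathcal U$ along a $t$-line. If $\tau\ne0$, we use $\varphi$ as a parameter. It increases when $\tau>0$, and Hamilton's equations become
\begin{equation}\label{ode}
t'=\tfrac12(h-|y'|^2),\qquad y''=-\tfrac12\pa_yh+\tfrac12(\pa_th)y',\qquad(\log|\tau|)'=-\tfrac12\pa_th .
\end{equation}

\begin{proof}[Proof of (1)]
Let $h=\e^2-t^2-|y|^2$ with $\e>0$ small. Consider a compact invariant subset of $\Sigma$. At its points where $t$ is extremal we have $Ht=0$, so $|t|\le\e$ on the whole set. Outside $\{t^2+|y|^2<1\}$ we have $|Ht|\ge c$, uniformly in $\e$. So along a trajectory that leaves $\mathcal U$, $t$ varies by at least a fixed amount. For small $\e$, the set therefore lies in $\mathcal U$, where $y''+ty'=y$. At a maximum of $|y|^2$ we get $0\ge(|y|^2)''=2|y'|^2+2|y|^2$. Hence the set lies in $\{y=y'=0\}$.

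It follows that along a trapped half-trajectory $y,y'\to0$ and $t'=(\e^2-t^2)/2+o(1)$, so $t\to\pm\e$. There are thus four closed trajectories, given by $t=\pm\e$, $y=0$ and the sign of $\tau$. Their exponents with respect to $\varphi$ are $\mp\e$ and the roots of $\mu^2\pm\e\mu-1$, so they are saddles. They are incomplete because $(\log|\tau|)'=\pm\e$.

The connecting trajectories fill the cylinders $\{y=y'=0,\ |t|<\e\}$, and they run in one direction for each sign of $\tau$. Along them, the linearized equation $y''+ty'=y$ has no non-zero solution decaying at both ends, by the maximum principle. The solutions decaying at $+\infty$ and at $-\infty$ form two spaces of dimension $n-2$, which are therefore complementary. This is the transversality in Assumption~\ref{B}, and Corollary~\ref{cor} applies.
\end{proof}

\begin{proof}[Proof of (2)]
Take $h=-2t+|y|^2$ near the origin. At $t=y=0$, $\tau>0$, the linearization of \eqref{ode} is $t'=-t$, $y''+y'+y=0$, which is attracting.
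\end{proof}

For (3) and (4) we exhibit $u\in D(P^*)$ with $(Pu,u)\ne(u,Pu)$. We use Green's formula: if the part of $P$ containing $t$-derivatives is $D_thD_t+bD_t$, with $b$ independent of $t$, then
\begin{equation}\label{green}
\int_{t>\delta}(Pu\,\bar f-u\,\overline{Pf})=i\int_{t=\delta}\bigl(bu\bar f+h(D_tu)\bar f+hu\,\overline{D_tf}\bigr).
\end{equation}

\begin{proof}[Proof of (3)]
Let $n=3$ and $h=-t^2-y^8$. Then $dt$ is causal everywhere, so $t$ is monotone on null trajectories. Moreover $Ht$ vanishes only on the closed trajectories over $t=y=0$. So a forward trapped trajectory eventually stays in $\mathcal U$ and has $t,y\to0$. In the affine parameter,
\[
(y^2)^{\cdot}=4y\eta,\qquad(y\eta)^{\cdot}=2\eta^2+8y^8\tau^2,\qquad(\eta^2)^{\cdot}=16y^7\eta\tau^2 .
\]
Since $y\to0$, the first two equations force $y\eta\le0$, and then $|\eta|$ is non-increasing. Also $\ell$ is constant.

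The flow between the sections $\{t=\mathrm{const}\ne0\}$ of each component of $p_2^{-1}(0)\setminus\{\xi=0\}$ preserves $dy\,d\eta\,d\varphi\,d\ell$. Consider the points of one section with $|\eta|+|\ell|\le K$ whose forward trajectories stay in $\mathcal U$. Their images keep $|\eta|+|\ell|\le K$, while $y\to0$ pointwise as $t\to0$. So they form a null set. By time reversal, almost every point of $\Sigma$ is non-trapping.

Let $V=\frac14y^2D_t$ near $t=y=0$. Let $\zeta(t,y)$ be a cut-off equal to $1$ near the origin. Define $u=0$ for $t\le0$, and for $t>0$
\[
u=\zeta\,e^{i\varphi}e^{-2i/t}a,\qquad a=t^{(i-1)/4}e^{-(1+i)y^2/(4t)}.
\]
We have $\int|a|^2dy=\sqrt{2\pi}$ and $-2D_ta+D_y^2a+\frac{y^2}{2t^2}a=0$. Hence, where $\zeta=1$,
\[
e^{-i\varphi}e^{2i/t}Pu=-D_tt^2D_ta+\tfrac14y^2D_ta-y^8(D_t+2t^{-2})^2a .
\]
This is $a$ times a polynomial in $t$ and $y^2/t$, so $Pu\in L^2(\{t>0\})$. In \eqref{green} we have $b=2+y^2/4$. For smooth $f$ the right hand side is $O(\delta^{1/4})$, so $u\in D(P^*)$. For $f=u$ it tends to $-2i(2\pi)^{3/2}\ne0$.
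\end{proof}

\subsection{A complete metric}

\begin{proof}[Proof of (4)]
On $\R^2\times\R^2$ we use polar coordinates $(r_j,\varphi_j)$ with dual variables $(\rho_j,\ell_j)$, and we set $t=\varphi_1-\varphi_2$, $\varphi=\varphi_2$. Let
\begin{gather*}
p_2=\rho_1^2+F\ell_1^2-\rho_2^2-r_2^{-2}\ell_2^2,\\
F=(1-\chi)r_1^{-2}+\chi F_1,\qquad F_1=r_2^{-2}(1-r_1t^2).
\end{gather*}
Here $\chi=\psi(r_1)\chi_1(r_2,t)$ has values in $[0,1]$ and equals $1$ near $(r_1,r_2,t)=(1,1,0)$. The function $\psi\in C_c^\infty(1/2,2)$ is non-decreasing for $r_1\le1$ and non-increasing for $r_1\ge1$. We take the support of $\chi_1$ so small that $F_1>0$ and $\psi'(F_1-r_1^{-2})\le0$ on it. Then
\[
-\pa_{r_1}F\ge2(1-\chi)r_1^{-3}+\chi r_2^{-2}t^2 .
\]
Since $1-\chi\ge0$ is smooth, $|\pa_t\chi|^2\le C(1-\chi)$. Hence $|\pa_tF|^2\le-C\pa_{r_1}F$.

Suppose a geodesic is defined on a maximal interval $[0,S)$ with $S<\infty$. Its position is bounded, since $g$ is constant outside a ball. In Cartesian coordinates $|\dot\xi|\le C|\ell_1||\xi|$. So it suffices to show that $\ell_1$ is integrable on $[0,S)$, for then $\xi$ is bounded and the geodesic extends. We have
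\[
\dot\ell_1=-(\pa_tF)\ell_1^2,\qquad \ddot r_1=-2(\pa_{r_1}F)\ell_1^2\ge0,
\]
and we may assume $\ell_1\ne0$. As $r_1$ is bounded, $\int_0^S(S-s)\ddot r_1\,ds<\infty$. Also $|(\log|\ell_1|)^{\cdot}|\le C\ddot r_1^{1/2}$. The Schwarz inequality gives $\log|\ell_1(s)|\le C+C|\log(S-s)|^{1/2}$, so $\ell_1$ is integrable. Thus $g$ is complete.

Let $V=2(r_1-1)r_2^{-2}D_t$ near $(1,1,0)$. There, on functions with the factor $e^{i\varphi}$,
\[
P=D_{r_1}^2-D_{r_2}^2-r_2^{-2}+r_1r_2^{-2}D_t(2-t^2D_t).
\]
Set $u=\zeta_1(r_1,r_2)\zeta_2(t)e^{i\varphi}e^{-2i/t}$ for $t>0$ and $u=0$ for $t\le0$. The cut-offs have small supports, and $\zeta_2=1$ near $0$. Since $(2-t^2D_t)e^{-2i/t}=0$, formula \eqref{green} shows $u\in D(P^*)$. For $f=u$, its right hand side equals $-4\pi i\int r_1r_2^{-2}|\zeta_1|^2dr_1dr_2\ne0$ for small $\delta$.
\end{proof}

\section{Proof of Theorem~\ref{closed}}\label{secclosed}

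Let $A=e^N\in SL(d,\Z)$ with $N$ real. Let $Q_t$ be a $1$-periodic analytic family of quadratic forms on $\R^d$, with signature $(d-1,1)$ and constant determinant. On $\R_t\times(\R/2\pi\Z)^d_y$, with dual variables $(\tau,k)$, consider the dual metric
\[
\tau^2+U_k(t),\qquad U_k(t)=Q_t(e^{tN}k).
\]
It is invariant under $(t,y)\mapsto(t+1,A^{\mathsf T}y)$, so it defines a Lorentzian metric on the closed quotient $X$. The volume density is a constant multiple of $dt\,dy$.

Along a geodesic, $k$ and $\tau^2+U_k(t)$ are constant and $\dot t=2\tau$. The geodesic is complete if and only if $t$ stays bounded on bounded intervals.

A function on $X$ has the form $\sum_{k\in\Z^d}u_k(t)e^{ik\cdot y}$ with $u_{Ak}(t)=u_k(t+1)$, and $\Box_g$ acts on $u_k$ by $D_t^2+U_k$. Each infinite $A$-orbit in $\Z^d$ contributes a summand $L^2(\R)$ to $L^2(X)$, and each finite orbit contributes $L^2$ of a circle. Therefore $\Box_g$ is essentially self-adjoint if and only if, for each $k$ with infinite orbit, $D_t^2+U_k$ is in the limit point case at both ends of $\R$ (\cite[Theorem~X.7]{RS}). Bounded potentials do not affect this property, so we can use Lemma~\ref{transfer} and its notation.

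\begin{proof}[Proof of (1)]
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\beta^{\pm1}$, $\beta=(3+\sqrt5)/2$. Write $k=k_+e_++k_-e_-$, where the eigenvectors $e_\pm$ have first component $1$. We set
\[
Q_t(k)=k_+k_--a^2k_+^2\sin^4\pi t,\qquad a=\pi\Big/\int_0^1\beta^t\sin^2\pi t\,dt .
\]
Then $U_k=k_+k_--a^2k_+^2\beta^{2t}\sin^4\pi t$. On a null geodesic with $k_+k_-<0$ and $\tau>0$, the time spent in $|t-n|\le1/2$ is at most
\[
C\int_\R(1+\beta^{2n}s^4)^{-1/2}ds=O(\beta^{-n/2}).
\]
This is summable, so all these geodesics are incomplete.

Let $k\in\Z^2\setminus\{0\}$, so that $k_+\ne0$. The potential $U_k$ is bounded as $t\to-\infty$, so that end is limit point. At $+\infty$ we apply Lemma~\ref{transfer} with $f=a|k_+|\beta^t$, which gives $\Theta_n=\pi|k_+|\beta^n$. The number $k_+\beta^n+k_-\beta^{-n}$ is the first component of $A^nk$, hence an integer. So $\Theta_n\to0$ modulo $\pi$, and the transfer matrices are
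\[
\pm\begin{pmatrix}2&\sqrt3\\\sqrt3&2\end{pmatrix}+o(1).
\]
Starting at a large $n$ from a vector with positive entries, we obtain a solution with $|c_n|\ge c\,3^n$. Since $\sum\beta^{-2n/3}9^n=\infty$, it is not in $L^2$. So $+\infty$ is limit point as well.
\end{proof}

\begin{proof}[Proof of (2)]
Let $d=3$ and
\begin{gather*}
e^{tN}k=(k_1+2tk_2+t^2k_3,\ k_2+tk_3,\ k_3),\\
Q_t(k)=k_2^2-k_1k_3-\pi^2k_1^2\sin^4\pi t .
\end{gather*}
The form $k_2^2-k_1k_3$ is invariant under $e^{tN}$, so
\[
U_k=k_2^2-k_1k_3-\pi^2(k_1+2tk_2+t^2k_3)^2\sin^4\pi t .
\]
On every geodesic, $|\dot t|\le C(1+t^2\sin^2\pi t)$. Crossing the interval $|t-n|\le1/|n|$ therefore takes time at least $c/|n|$. The sum diverges, so $X$ is complete.

The vector $k=(1,0,1)$ has an infinite orbit. We apply Lemma~\ref{transfer} with $f=\pi(1+t^2)$. Then
\[
\Theta_n=\frac{\pi n(n+1)}2+\Theta,\qquad\Theta=\frac{2\pi}3-\frac1{4\pi}\in\Bigl(\frac\pi3,\frac{2\pi}3\Bigr).
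\]
The transfer matrices are $\pm T(\Theta)+O(n^{-2})$. As $\det T(\Theta)=1$ and $|\operatorname{tr}T(\Theta)|=4|\cos\Theta|<2$, the matrix $T(\Theta)$ is conjugate to a rotation. Hence every sequence $c_n$ is bounded. Since $\sum n^{-4/3}<\infty$, all solutions are in $L^2$ near $+\infty$. This is the limit circle case.
\end{proof}

\appendix
\section{Classical trajectories}\label{appa}

\begin{lem}\label{escape}
Let $\omega_0=x\cdot v/(\jap{x}|v|)$. There is $R_0$ with the following property. If $|x|\ge R_0$ and $\omega_0\le0$ at some point of a trajectory, then $|x(t)|\ge c|t|$ and $\omega_0\le-1/2$ for large $-t$. Every trajectory which is not backward trapped contains such a point. Non-trapping trajectories are complete for $H_{p_m}$.
\end{lem}

\begin{proof}
Let $e=|\xi|^{1-m}|v|\asymp1$. As in Lemma~\ref{far}, for $|x|\to\infty$,
\[
H\jap{x}=e\,\omega_0,\qquad H\omega_0=\frac{e}{\jap{x}}(1-\omega_0^2+o(1)),\qquad H\log|\xi|=o(\jap{x}^{-1}).
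\]
For large $R_0$ we thus have $H\omega_0\ge c/\jap{x}$ when $|x|\ge R_0$ and $|\omega_0|\le1/2$. Going backward from the given point, $\omega_0$ becomes and stays negative, and $|x|$ increases. Since $\jap{x(t)}\le C\jap{t}$, the function $\omega_0$ reaches $-1/2$ and stays below it. This gives $|x(t)|\ge c|t|$. The second claim follows from the formula for $H\jap{x}$. The same arguments apply forward in time. On a non-trapping trajectory we get $|\xi(t)|=O(|t|^\delta)$ for all $\delta>0$, so $\int|\xi|^{1-m}dt$ diverges at both ends.
\end{proof}

\begin{lem}\label{linear}
Let $\gamma\subset\Sigma$ be a hyperbolic closed trajectory and $\lambda=\lambda_\gamma$. Let $q=\tau^{1-m}p_m$, with $\tau>0$ homogeneous of degree $1$.
\begin{enumerate}
\item $\lambda$ is a multiplier of $\gamma$, so $\lambda\ne1$. The flow of $H_q$ on $S^*\R^n$ has one further multiplier at $\gamma$, also equal to $\lambda$.
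\item Under Assumption~\ref{B}, $W^u(\gamma_j)\cap W^s(\gamma_k)=\emptyset$ if $\lambda_{\gamma_j}<1<\lambda_{\gamma_k}$.
\item Let $\lambda>1$, $\kappa^-_\gamma<1$, and let $W$ be the local unstable manifold of $\gamma$ for $H_q$ in $S^*\R^n$. The values at $\rho\in\gamma$ of the fields $H_\psi$, with $\psi$ homogeneous of degree $1$ and $\psi|_W=0$, project onto the sum of the generalized eigenspaces of the Poincar\'e map with moduli $>\lambda$. One of these moduli is $\lambda/\kappa_\gamma^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal G$ be the period map of $H_q$ followed by $\xi\mapsto\lambda\xi$. It fixes a lift of $\rho$ to $T^*\R^n$, and it multiplies both $q$ and $\alpha=\xi\cdot dx$ by $\lambda$. The radial vector and $H_q$ are fixed by $d\mathcal G$, and the linearized Poincar\'e map in $S^*\R^n$ is the map induced on the quotient by their span. The covectors $\alpha$ and $dq$ vanish on this span. They are independent because $\pa_\xi p_m\ne0$. This proves (1).

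Since $d\mathcal G$ multiplies the symplectic form by $\lambda$, its generalized eigenspaces for $\kappa$ and $\lambda/\kappa$ are dual to each other, and all other pairs are orthogonal. Let $\lambda>1$, and let $d$ be the number of eigenvalues of modulus $<1$. Then $d$ eigenvalues have modulus $>\lambda$, and $1,1,\lambda,\lambda$ are four further eigenvalues. So $d\le n-2$ and $\dim W^s(\gamma)\le n-1$. Likewise $\dim W^u(\gamma)\le n-1$ if $\lambda<1$. Two such manifolds which share the flow direction cannot be transversal in $\Sigma$, whose dimension is $2n-2$. This proves (2).

The tangent space of the cone over $W$ is the sum of the generalized eigenspaces with moduli $\ge1$. The vectors $H_\psi$ fill its symplectic orthogonal, which is the sum of those with moduli $>\lambda$. This proves (3).
\end{proof}

\begin{lem}\label{average}
Let $K\subset\Sigma$ be compact and backward invariant. Suppose every backward trajectory in $K$ converges to one of finitely many closed trajectories $\gamma$ with $\lambda_\gamma<1$. If $G-\log|\xi|$ is smooth and homogeneous of degree $0$, then $H(G+\ell)>0$ on $K$ for some smooth $\ell$ homogeneous of degree $0$.
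\end{lem}

\begin{proof}
By Poincar\'e recurrence, every invariant probability measure on $K$ is carried by these closed trajectories, so $HG$ has positive integral against it. Hence $S^{-1}\int_0^S(HG)\circ\Phi_{-t}\,dt>0$ on $K$ for some large $S$. Otherwise a limit of empirical measures would be an invariant measure with non-positive integral. We take $\ell=S^{-1}\int_0^SG\circ\Phi_{-t}\,dt-G$.
\end{proof}

\section{Transfer matrices across quartic zeros}\label{appb}

\begin{lem}\label{transfer}
Let $f>0$ be smooth on $[0,\infty)$, with $|f^{(j)}|\le C_jf$ for all $j$ and $f(t)\to\infty$. Set $\Theta_n=\int_n^{n+1}f\sin^2\pi t\,dt$ and
\[
T(\Theta)=2\begin{pmatrix}\cos\Theta&\sin(\frac\pi3+\Theta)\\ \sin(\frac\pi3-\Theta)&\cos\Theta\end{pmatrix}.
\]
There is a bounded real function $q$ with the following property. For each $n\ge1$, the real solutions of $F''+(f^2\sin^4\pi t+q)F=0$ on $t\ge1/2$ have linear coordinates $c_n\in\R^2$ such that
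\[
c_{n+1}=\bigl(T(\Theta_n)+O(f(n)^{-1})\bigr)c_n,\qquad \int_{n-1/2}^{n+1/2}F^2dt\asymp f(n)^{-2/3}|c_n|^2 .
\]
\end{lem}

\begin{proof}
The equation $Y''+\zeta^4Y=0$ has the even and odd solutions
\[
Y_0=\sqrt{\pi|\zeta|/6}\;J_{-1/6}(|\zeta|^3/3),\qquad Y_1=\operatorname{sgn}\zeta\,\sqrt{\pi|\zeta|/6}\;J_{1/6}(|\zeta|^3/3).
\]
With $\phi=|\zeta|^3/3\to\infty$, the asymptotics of the Bessel functions give
\[
|\zeta|Y_0=\cos(\phi-\tfrac\pi6)+O(\phi^{-1}),\qquad \zeta Y_1=\cos(\phi-\tfrac\pi3)+O(\phi^{-1}),
\]
and these may be differentiated in $\phi$. In particular $Y_0,Y_1\in L^2(\R)$.

Let $\Omega(t)=f(t)\sin^2\pi t$. On $|t-n|\le1/2$, define $\zeta$ by $\zeta^3/3=\int_n^t\Omega$. Then $f(n)^{-1/3}\zeta$ is bounded in $C^\infty$ and its derivative is bounded below, uniformly in $n$. So $q=-(\zeta')^{1/2}((\zeta')^{-1/2})''$ is bounded. With this $q$, the solutions on the interval are exactly
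\[
F=(\zeta')^{-1/2}\bigl(a_nY_0(\zeta)+b_nY_1(\zeta)\bigr),
\]
and we set $c_n=(a_n,b_n)$. The $L^2$ estimate follows by changing variables.

Near $t=n+1/2$, both $\Omega$ and $\phi=\int_n^t\Omega$ are comparable to $f(n)$, and $\zeta^2\zeta'=\Omega$. From the two sides of this point, $\Omega^{1/2}F$ equals
\begin{gather*}
a_n\cos(\phi-\tfrac\pi6)+b_n\cos(\phi-\tfrac\pi3),\\
a_{n+1}\cos(\Theta_n-\phi-\tfrac\pi6)-b_{n+1}\cos(\Theta_n-\phi-\tfrac\pi3),
\end{gather*}
respectively, up to errors $O((|c_n|+|c_{n+1}|)/f(n))$. The same holds for the $\phi$-derivatives. Matching values and derivatives gives, with the same error,
\[
e^{i\Theta_n}\bigl(a_ne^{-i\pi/6}+b_ne^{-i\pi/3}\bigr)=a_{n+1}e^{i\pi/6}-b_{n+1}e^{i\pi/3}.
\]
Solving for $(a_{n+1},b_{n+1})$ gives the matrix $T(\Theta_n)$.
\end{proof}

\end{document}
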